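\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\QM}{\mathcal Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{theorem}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\begin{document}

\title[Hecke operators and overconvergence]{Hecke operators, Galois deformations, and overconvergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
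Let $p\ge 5$ be a prime. We characterize overconvergence of $p$-adic modular forms in terms of the Hecke operators away from $p$. Consider the forms whose Fourier coefficients are supported on integers prime to $p$ and to the level. We prove that the nearly overconvergent ones constitute exactly the dual of the ring of rigid analytic functions on the space of $p$-adic eigensystems of the given weight. The overconvergent ones constitute the dual of the ring of functions on the locus where a Hodge--Tate--Sen weight vanishes. In particular, every $p$-adic eigensystem belongs to a nearly overconvergent form. No hypothesis is made on the slope or on the residual representation. The proof rests on a linear comparison between the adic filtration of the big Hecke algebra and the weight filtration of quasimodular forms. This comparison also gives an analogue, for the universal eigenform, of Coleman's conjecture on the Eisenstein family.
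\end{abstract}

\maketitle

\section{Introduction}
Throughout the paper $p\ge 5$ is a prime and $N$ is a natural number prime to $p$. Coefficients are taken in a finite extension $K$ of $\Q_p$ with valuation ring $O$, and $v_p(p)=1$. The valuation $v_p(f)$ of a $q$-series is the infimum of the valuations of its coefficients.

Coleman and Mazur asked how far into the supersingular region the functions of the Eisenstein family converge, cf.\ \cite[p.\ 43]{CM}. Kiming and Rustom \cite{KR} gave explicit rates at integral weights. Coleman \cite{Co} conjectured a rate that is proportional to $v_p(w)$ near the boundary of the weight disc, where $w$ is the usual coordinate. This was proved, with a corrected constant, by Advocaat, Kiming, and Wiese \cite{AKW}.

The Eisenstein family is one curve in the three-dimensional space of all $p$-adic eigenforms. At most points of that space there is no finite slope, so the $U$ operator is of no help. Our aim is to determine the overconvergence properties of the whole space. This leads to a criterion for overconvergence that applies also to forms that are not eigenforms.

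We need some notation. Let $\V=\V(N)$ be Katz' space of $p$-adic modular functions of tame level $\Gamma_1(N)$. Let $\T=\T(N)$ be the big Hecke algebra over $\Z_p$, topologically generated by the diamond operators and the $T_\ell$ with $\ell\nmid Np$. It is a complete Noetherian semilocal ring. We write $\m$ for its Jacobson radical and $\X$ for its rigid generic fibre. A point $x$ of $\X$ carries a two-dimensional Galois representation $r_x$. Under mild hypotheses the connected components of $\X$ are universal deformation spaces, cf.\ \cite{Bo}. The product of the two Hodge--Tate--Sen weights of $r_x$ is an analytic function $\delta\in\OO(\X)$.

A continuous $\Z_p$-linear map $\phi\colon\T\to K$ defines a series
$$
f_\phi=\sum_{(n,Np)=1}\phi(T_n)q^n .
$$
These series form a closed subspace $\V^\circ$ of $\V(N^2)$, and each $f\in\V^\circ$ comes from a unique functional $\phi_f$. If $N=1$, then $\V^\circ$ is simply the kernel of $U$. In general it contains the \emph{depletion} $g^\circ=\sum_{(n,Np)=1}a_n(g)q^n$ of every $g\in\V(N)$.

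Let $X(\rho)$ be the locus $v_p(E_{p-1})\le\rho$ in the modular curve, and let $\|\cdot\|_\rho$ be the supremum norm on it. A $p$-adic form $f$ of weight $k\in\Z$ is \emph{overconvergent} if it extends to $X(\rho)$ for some $\rho>0$. It is \emph{nearly overconvergent} if, for some $n\ge1$ and $\rho>0$,
\begin{equation}\label{eq:noc}
f=\sum_{j\ge0}g_j\cdot E_2(q^{p^n})^j,\qquad g_j\in H^0(X(\rho),\omega^{k-2j}),\qquad \|g_j\|_\rho=O(p^{-j}).
\end{equation}
This says that $f$ is the value at the unit root splitting of a function that is analytic on a neighbourhood of that splitting. It is the notion of Graham, Pilloni, and Rodrigues Jacinto \cite{GPR}, which builds on \cite{AI}, written in coordinates. A general weight $\kappa\colon\Z_p^\times\to K^\times$ can be written $\kappa(u)=u^k\kappa_0(u)$ with $\kappa_0$ trivial on $\mu_{p-1}$. Following Coleman, we call a form $f$ of weight $\kappa$ (nearly) overconvergent if $f/E_{\kappa_0}$ is so, where $E_{\kappa_0}$ is the member of weight $\kappa_0$ of the Eisenstein family. The choice of $k$ does not matter, cf.\ Proposition \ref{prop:expansion}.

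The closest earlier result is the following. Its second statement was conjectured by Gouv\^ea and is also proved in \cite{Ho} and \cite{Pa1}.

\begin{theorem}[Pan \cite{Pa2}]
The action of $\T$ on overconvergent forms extends to $\OO(\X)$. The Galois representation of an overconvergent eigenform of weight $k$ has Hodge--Tate--Sen weights $0$ and $k-1$.
\end{theorem}

In \cite{Pa1}, Pan proves a converse for individual eigensystems under irreducibility hypotheses, using completed cohomology and perfectoid geometry. Our first two theorems give the converse for the whole space of forms. Let $\X_\kappa\subseteq\X_K$ be the fibre of the weight map over $\kappa$, and let $\X_\kappa^0\subseteq\X_\kappa$ be the closed subspace defined by $\delta$.

\begin{thmx}\label{thm:A}
Let $f\in\V^\circ$ have weight $\kappa$. The following are equivalent.
\begin{enumerate}[(i)]
\item $f$ is nearly overconvergent.
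\item There are $\eps>0$ and $C$ such that $v_p(tf)\ge\eps n-C$ for all $n\ge 0$ and $t\in\m^n$.
\item $\phi_f$ extends to a continuous functional on $\OO(\X)$.
\end{enumerate}
Thus $f\mapsto\phi_f$ identifies the nearly overconvergent forms of weight $\kappa$ in $\V^\circ$ with the continuous dual of $\OO(\X_\kappa)$.
\end{thmx}

\begin{thmx}\label{thm:B}
The same map identifies the overconvergent forms of weight $\kappa$ in $\V^\circ$ with the continuous dual of $\OO(\X^0_\kappa)$.
\end{thmx}

Theorem \ref{thm:A} is a $\mathrm{GL}_2$ version of Amice's theorem \cite{Am} that the locally analytic functions on $\Z_p$ are dual to the analytic functions on the open unit disc. Theorem \ref{thm:B} can be read as an ``$R=\T$'' theorem for overconvergent forms. Evaluation at a point of $\X$ is a continuous functional on $\OO(\X)$, so \emph{every} eigenform in $\V^\circ$ is nearly overconvergent. As far as we know, this was previously available only for twists of overconvergent eigenforms by characters \cite{AI,GPR}.

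We reach both theorems through a study of classical quasimodular forms. Put $\theta=q\,d/dq$. Let $\Sigma_m$ be the set of eigensystems $x\colon\T\to\overline{\Q}_p$ of the forms $\theta^jg$ with $j\ge0$ and $k+2j\le m$. Here $g$ is a classical eigenform of weight $k\ge1$ on $\Gamma_1(N)$, or else $g=E_2$ and $k=2$. Put
$$
I_m=\bigcap_{x\in\Sigma_m}\ker x .
$$

\begin{thmx}\label{thm:C}
There are a real number $c>0$ and an integer $C>0$, depending only on $p$ and $N$, such that for all $m\ge1$,
$$
\m^{Cm}\subseteq I_m+p^m\T\qquad\text{and}\qquad I_m\subseteq\m^{\lfloor cm\rfloor}.
$$
\end{thmx}

The first inclusion comes from a bound for the denominators of congruences between quasimodular forms. We obtain that bound by playing a contraction property of the Hecke operators against the fact that $12\,\theta\circ\partial/\partial E_2$ acts on depleted forms as the function $\delta$. The second inclusion follows from the first by counting. Each irreducible component of $\T$ has dimension at most $4$ and carries $\gg m^3$ points of $\Sigma_m$, and this leaves no room in $I_m$ for an element of small order. The count reverses Medvedovsky's nilpotence method \cite{Me}, in which a comparison of filtrations is used to bound the dimension of a mod $p$ Hecke algebra from below.

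The deep inputs are Sen's theory in families and the vanishing of adjoint Selmer groups, due to Newton and Thorne. We do not compute the constants $c$ and $C$. Section \ref{sec:appl} contains the analogue of Coleman's conjecture and a completeness theorem for eigenforms of infinite slope.

\section{Preliminaries on $p$-adic modular forms}\label{sec:prelim}

\subsection{Hecke algebras and quasimodular forms}
We recall standard facts from \cite{Ka1,Ka2,Go,Em}. Let $M_k$ be the module of classical forms of weight $k$ on $\Gamma_1(N)$ with $q$-expansion in $O[[q]]$. The ring $\V$ is the closure of $\sum_kM_k[1/p]$ in $O[[q]][1/p]$. It carries isometric diamond operators $\langle d\rangle$ for $d\in(\Z/N\Z)^\times$ and $[u]$ for $u\in\Z_p^\times$, where $[u]=u^k$ on $M_k$. A form has weight $\kappa$ if $[u]f=\kappa(u)f$ for all $u$. The forms of weight $k\in\Z$ are the sections of $\omega^k$ on $X(0)$. They include the classical forms of weight $k$ on $\Gamma_1(N)\cap\Gamma_0(p^n)$, and $E_2$ has weight $2$.

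The algebra $\T$ is the inverse limit of the $\Z_p$-Hecke algebras of $\bigoplus_{1\le k\le m}M_k$. It is reduced and $p$-torsion free, and its profinite topology is the $\m$-adic one. It acts on $\V$ by operators of norm at most $1$, and $t\mapsto tf$ is continuous for each $f$. It is topologically generated by the traces of an odd two-dimensional pseudorepresentation of $G_{\Q,Np}$. The natural map $\T(N^2)\to\T(N)$ is surjective and takes radical onto radical.

Let $\QM_m=\QM_m(N)\subset\V$ be the space of quasimodular forms
$$
F=\sum_{w=0}^mF_w,\qquad F_w=\sum_jF_{w,j}E_2^j,
$$
where $F_{w,j}$ is a classical form of weight $w-2j$ on $\Gamma_1(N)\cap\Gamma_0(p^2)$. The $F_{w,j}$ are determined by the $q$-expansion of $F$. Put $\partial=\partial/\partial E_2$ and $\partial^{[i]}=\partial^i/i!$. In weight $w$ one has $12(\partial\theta-\theta\partial)=w$, cf.\ \cite[\S5.3]{Za}. Hence, for $g$ as in the definition of $\Sigma_m$ and $j\ge1$,
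\begin{equation}\label{eq:sl2}
12\,\partial\theta^jg=j(j+k-1)\theta^{j-1}g .
\end{equation}
Also, $\partial g$ is a constant. Depletion is a linear combination of translations $\tau\mapsto\tau+a$ with $a\in\Q$, so it commutes with $\partial$ and $\theta$. It kills constants.

\begin{lem}\label{lem:duality}
The map $\phi\mapsto f_\phi$ is a Hecke equivariant isometry from the continuous dual of $\T$ into $\V(N^2)$, and $\phi(t)=a_1(tf_\phi)$. The functionals that vanish on $I_m$ correspond to a subspace $\QM_m^\circ$ of $\QM_m(N^2)$. For every $f\in\V^\circ$ there is $f_m\in\QM_m^\circ$ with
\begin{equation}\label{eq:approx}
v_p(f-f_m)\ge\inf_{t\in I_m}v_p(\phi_f(t)).
\end{equation}
\end{lem}

\begin{proof}
After enlarging $K$, the functionals vanishing on $I_m$ are spanned by the $x\in\Sigma_m$. By newform theory, $f_x=(\theta^jg)^\circ$ for an eigenform $g$ with $a_1(g)=1$. This is an eigenform in $\QM_m(N^2)$ with eigensystem $x$. So equivariance and the formula $\phi(t)=a_1(tf_\phi)$ hold for these functionals. The formula shows that the map is isometric on them.

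Now let $\phi$ be arbitrary. As $\T/I_m$ is finite and free over $\Z_p$, we can write $\T=I_m\oplus W$. Let $\phi_m$ agree with $\phi$ on $W$ and vanish on $I_m$. The norm of $\phi-\phi_m$ is then the norm of $\phi$ on $I_m$. This tends to $0$, because $\T$ is compact and $\bigcap I_m=0$. All the assertions follow.
\end{proof}

\subsection{The space $\X$}
For $e\ge1$, let $\T_e^+$ be the $p$-adic completion of $\T[\m^e/p]\subset\T[1/p]$, and put $\T_e=\T_e^+[1/p]$. The space $\X$ is the increasing union of the affinoids $\X_e=\operatorname{Sp}\T_e$. It is reduced, $\OO(\X)=\varprojlim\T_e$, and $\T[1/p]$ is dense in this ring. For a functional $\phi$ on $\T$ put
$$
v_e(\phi)=\inf\{v_p(\phi(t))-s : s\ge0,\ t\in\m^{es}\}.
$$
Then $\phi$ extends continuously to $\T_e$ if and only if $v_e(\phi)>-\infty$. In that case its values on $\T_e^+$ have valuation at least $v_e(\phi)$. A functional extends to $\OO(\X)$ if and only if it extends to some $\T_e$. If $\phi_f$ extends to $\T_e$ and $a\in\T_e$, we define $af\in\V^\circ$ by $\phi_{af}(t)=\phi_f(at)$.

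There is a monic quadratic polynomial $P(z)\in\OO(\X)[z]$ whose value at each point $x$ is the Sen polynomial of $r_x$ at $p$. This follows from Sen's theory for Banach algebras \cite{Se}, applied to the Cayley--Hamilton algebra of the pseudorepresentation; cf.\ also \cite{Pa2}. We normalize signs so that the roots at $\theta^jg$ are $j$ and $j+k-1$. By definition, $\delta=P(0)$. Iterating \eqref{eq:sl2} on eigenforms gives
\begin{equation}\label{eq:sen}
12^i\,\theta^i\partial^iF=P(0)P(1)\cdots P(i-1)\,F\qquad(F\in\QM_m^\circ).
\end{equation}
Note that $\theta$ is an isometry on depleted series.

\subsection{Two estimates}
From now on we write $A=E_{p-1}$. If $N\le4$, geometric statements are to be understood after adding an auxiliary level and taking invariants, as in \cite{Ka1}.

Let $e\ge2$, and let $g$ have weight $w\in\Z$ with $\|g\|_{1/e}\le1$. The form $A^{|w|+1}g$ has weight at least $4$, and its Katz expansion \cite[\S2.6]{Ka1} gives
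\begin{equation}\label{eq:katz}
g=\sum_{i\ge0}b_iA^{-i-|w|-1},\qquad b_i\in M_{w+(i+|w|+1)(p-1)},\qquad v_p(b_i)\ge i/e .
\end{equation}

Fix $n\ge1$. For small $\rho$, let $Y(\rho)\subset X_1(Np^n)$ be the locus above $X(\rho)$ where the level structure at $p$ generates the canonical subgroup. It is a finite \'etale cover of $X(\rho)$ with group $(\Z/p^n\Z)^\times$, and we again write $\|\cdot\|_\rho$ for the supremum norm on it. Since the Igusa curve is irreducible, $\|G\|_0=p^{-v_p(G)}$.

\begin{lem}\label{lem:growth}
There are $\rho_n,C_n>0$ such that every classical form $G$ of weight $w$ on $\Gamma_1(Np^n)$ satisfies
$$
\|G\|_\rho\le p^{C_n\rho w}\,\|G\|_0\qquad(0\le\rho\le\rho_n).
$$
\end{lem}

\begin{proof}
For small $\rho$, and after extending scalars, $Y(\rho)\setminus Y(0)$ is a finite union of annuli of width $O(\rho)$ attached to $Y(0)$, cf.\ \cite{BL}. On these annuli $|\Delta|=1$. The rational function $\psi=G^{12}/\Delta^w$ on $X_1(Np^n)$ has degree $O(w)$. On an annulus with parameter $z$, the logarithm of the norm of $\psi$ on $|z|=r$ is piecewise linear in $\log r$. If $s\ne0$ is one of its slopes, then $\psi$ takes some value at least $|s|$ times, so $|s|\le\deg\psi$. At the end adjacent to $Y(0)$, the norm tends to $\|G\|_0^{12}$. The claim follows.
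\end{proof}

\begin{lem}\label{lem:mahler}
Let $\Phi\in\V[u]$ have degree at most $m$, and suppose that $v_p(\Phi(u))\ge0$ for $u\in1+p\Z_p$. Then the coefficients of $\Phi(u)$ have valuation at least $-2m$. For $n\ge1$, the coefficients of $\Phi(1+p^ny)\in\V[y]$ have valuation at least $-m/p^{n-1}$.
\end{lem}

\begin{proof}
By Mahler's theorem, $\Phi(u)=\sum_{s\le m}\beta_s\binom{(u-1)/p}{s}$ with $v_p(\beta_s)\ge0$. The denominators of the $s$th binomial polynomial divide $p^ss!$, which gives the first claim. The Gauss valuation of $\binom{p^{n-1}y}{s}$ is
$$
\sum_{1\le r<n}\lceil s/p^r\rceil-\sum_{r\ge1}\lfloor s/p^r\rfloor\ge-s/p^{n-1},
$$
which gives the second.
\end{proof}

\section{Quasimodular forms and overconvergence}\label{sec:quasi}

In the first two subsections the tame level is arbitrary. They will later be applied at level $N^2$.

\subsection{Quasimodular expansions}

\begin{dfn}\label{def:expansion}
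A \emph{quasimodular expansion} of $f\in\V$ is a representation $f=\sum_{m\ge0}F_m$ with $F_m\in\QM_m$ such that, for some $\eps>0$ and $b\ge0$,
$$
v_p(\partial^{[i]}F_m)\ge\eps m-b(i+1)\qquad\text{for all }m,i\ge0 .
$$
It is \emph{holomorphic} if $\partial F_m=0$ for all $m$.
\end{dfn}

By the Leibniz rule, the product of two such expansions is again one.

The Eisenstein family has holomorphic expansions. Indeed, for $\kappa_0$ trivial on $\mu_{p-1}$ we have $E_{\kappa_0}=E(w)$, where $w=\kappa_0(1+p)-1$ and $E\in1+w\Z_p[[w,q]]$, cf.\ \cite[\S2.2]{CM}. Let $w_i$ correspond to the weight $i(p-1)$, so that $E(w_i)$ is a classical form on $\Gamma_0(p)$. Newton interpolation gives
$$
E(w)=\sum_{i\ge0}D_i\prod_{j<i}(w-w_j),
$$
where $D_i\in\Z_p[[q]]$ is a linear combination of $E(w_0),\dots,E(w_i)$. The $i$th term has valuation at least $i\min(1,v_p(w))$.

\begin{prop}\label{prop:expansion}
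Let $f\in\V$ have weight $\kappa$.
\begin{enumerate}[(i)]
\item $f$ is nearly overconvergent if and only if it has a quasimodular expansion.
\item If $f$ is overconvergent, it has a holomorphic expansion. Conversely, $f$ is overconvergent if it has a quasimodular expansion with $\sum_m\partial^{[i]}F_m=0$ for all $i\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that the weight is $k\in\Z$. Given $n\ge1$, put $Z=E_2(q^{p^n})$. Then $E^{(n)}=E_2-p^nZ$ is a classical form on $\Gamma_0(p^n)$.

\smallskip
\emph{Construction of expansions.} Let $g$ be as in \eqref{eq:katz}, and expand each power of $A$ as a series in $A-1\in p\Z_p[[q]]$. The term containing $b_i(A-1)^s$ has weight at most $p(i+s+|w|+1)$ and valuation at least $(i+s)/e$. So $g$ has a holomorphic expansion $\sum G_m$ with
\begin{equation}\label{eq:holo}
v_p(G_m)\ge\eps(m-p|w|-p)\qquad\text{for every }0\le\eps\le1/(pe).
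\end{equation}

Apply this to a multiple of $E^{(n)}$ and collect finitely many initial terms into one. As $Z$ is integral, we obtain an expansion $Z=\sum Z_m$ in which all $Z_m$ are integral, and $\partial Z_m=0$ except for one $m$, where $\partial Z_m=p^{-n}$. For all small $\eps$ we therefore have $v_p(\partial^{[i]}Z_m)\ge\eps m-\frac12-ni$.

Now let $f$ be as in \eqref{eq:noc}. We may assume $\rho=1/e$ and $\eps\le1/(8p)$. By \eqref{eq:holo} and the Leibniz rule, $g_jZ^j$ has an expansion $\sum_mF_{m}^{(j)}$ with
$$
v_p(\partial^{[i]}F_m^{(j)})\ge\eps m+j/4-ni-C,
$$
where $C$ is independent of $i,j,m$. Summing over $j$ in each finite-dimensional space $\QM_m$ gives a quasimodular expansion of $f$.

\smallskip
\emph{The converse.} Let $f=\sum F_m$ be an expansion with constants $\eps$ and $b$. Choose $n\ge\max(2,b+1)$ with $p^{1-n}\le\eps/2$. Let $F_{m,w}$ be the part of $F_m$ of weight $w$, and put
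$$
\Phi_{m,i}(u)=\sum_{w\le m}u^w\,\partial^{[i]}F_{m,w}.
$$
For $u\in\Z_p^\times$ this equals $u^{2i}[u]\partial^{[i]}F_m$. By Lemma \ref{lem:mahler}, the coefficients of $\Phi_{m,i}(1+p^ny)$ have valuation at least $\eps m/2-b(i+1)$. So $\Phi_i=\sum_m\Phi_{m,i}$ converges in the Tate algebra $\V\langle y\rangle$, where $u=1+p^ny$. Evaluating at $y\in\Z_p$ shows that
\begin{equation}\label{eq:Phi}
\Phi_0(u)=u^kf,\qquad\text{and}\qquad\Phi_i=0\ \text{ if }\ \sum_m\partial^{[i]}F_m=0 .
\end{equation}

We now remove the mixture of weights by means of the Eisenstein series
$$
h=1+\Big(\frac12-\frac1{p^n}\Big)^{-1}\sum_{r\ge1}\Big(\sum_{d\mid r,\ d\equiv1\,(p^n)}1-\sum_{d\mid r,\ d\equiv-1\,(p^n)}1\Big)q^r
$$
of weight $1$ on $\Gamma_1(p^n)$. As $h\equiv1\pmod{p^n}$, we may substitute $u=h^{-1}$ in \eqref{eq:Phi}.

Taylor's formula at $E_2=E^{(n)}$ reads
$$
F_{m,w}=\sum_j(p^nZ)^jc_{m,w,j},\qquad c_{m,w,j}=\sum_i\binom{i+j}{j}(-p^nZ)^i\partial^{[i+j]}F_{m,w},
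$$
and $c_{m,w,j}$ is a classical form of weight $w-2j$. Put
$$
g_{m,j}=p^{nj}\sum_wh^{k-w}c_{m,w,j}=p^{nj}h^k\sum_i\binom{i+j}{j}(-p^nZ)^i\Phi_{m,i+j}(h^{-1}).
$$
The $i$th term on the right has valuation at least $\eps m/2+i+j-b$. Moreover, $\sum_jg_{m,j}Z^j=h^k\Phi_{m,0}(h^{-1})$. With $g_j=\sum_mg_{m,j}$, we get from \eqref{eq:Phi} that $f=\sum_jg_jZ^j$. Under the hypothesis in (ii) we also get $g_j=0$ for $j\ge1$.

It remains to see that the $g_j$ overconverge. For small $\rho$, Lemma \ref{lem:growth} gives $\|h^{p-1}-A\|_\rho<p^{-\rho}$. Hence $p^{-\rho}\le|h|\le1$ on $Y(\rho)$. The form $h^{m-k}g_{m,j}$ is classical of weight $m-2j$ on $\Gamma_1(Np^n)$. So the same lemma gives
$$
\log_p\|g_{m,j}\|_\rho\le(C_n+1)\rho(m+|k|)-\eps m/2-j+b .
$$
For small $\rho$ the series $g_j$ therefore converges on $Y(\rho)$, and $\|g_j\|_\rho=O(p^{-j})$. The identity $f=\sum g_jZ^j$ holds on $Y(0)$, and $f$ and $Z$ come from $X(0)$. Averaging over $(\Z/p^n\Z)^\times$ replaces the $g_j$ by forms on $X(\rho)$, at the cost of a bounded factor. This settles the case of integral weight.

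\smallskip
\emph{General weights.} Let $\kappa=u^k\kappa_0$. Multiplication by the holomorphic expansion of $E_{\kappa_0}$ gives the required expansions of (nearly) overconvergent forms. Conversely, an expansion of $f$ gives one of $fE_{\kappa_0^{-1}}$, and the hypothesis in (ii) is preserved. So this form of weight $k$ is (nearly) overconvergent. By the case already treated, $E_{\kappa_0}E_{\kappa_0^{-1}}$ is an overconvergent function. It is congruent to $1$ on $X(0)$, and hence invertible on $X(\rho)$ for small $\rho$. Dividing by it finishes the proof.
\end{proof}

\subsection{Contraction by Hecke operators}
For $F\in\QM_m$ put
$$
\gamma(F)=\min_{i\ge0}v_p(\partial^{[i]}F).
$$
The next statement is a version of the analyticity in \cite{Pa2} that allows powers of $E_2$ and keeps track of the weight. As in \cite{Pa2} and in the Integrality Lemma of \cite{KR}, the point is that isogenies of degree prime to $p$ preserve the Hasse invariant.

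\begin{prop}\label{prop:decay}
There are $c_0,C_0>0$ such that for all $F\in\QM_m$ and $t\in\m^n$,
$$
v_p(tF)\ge\gamma(F)+c_0n-C_0(m+1).
$$
\end{prop}

\begin{proof}
Lemma \ref{lem:mahler}, applied to $u\mapsto u^{2i}[u]\partial^{[i]}F$, gives $v_p(\partial^{[i]}F_w)\ge\gamma(F)-2m$. The same bound then holds for
$$
F_{w,j}=\sum_i\binom{i+j}{j}(-E_2)^i\partial^{[i+j]}F_w .
$$
Fix $e\ge2$ with $1/e\le\rho_2$. By Lemma \ref{lem:growth}, it suffices to prove $v_p(tF)\ge c_0n-O(m+1)$ when $F=gE_2^j$ has weight $w\le m$ and $\|g\|_{1/e}\le1$.

For $r\in\Z$, let $L_r\subset\V$ be the closure of the sum of the modules
$$
W_{s,a,j}=p^sA^aE_2^j\,M_{w-a(p-1)-2j}\qquad(s,j\ge0,\ a\in\Z,\ es+a-j\ge r).
$$
Such a module is zero unless $a\le w$. Hence the elements of $L_r$ have valuation at least $(r-w)/e$. By \eqref{eq:katz}, our form $F$ lies in $L_{-e-w-1}$. So it is enough to find $D$, independent of $w$ and $r$, with $\m^DL_r\subseteq L_{r+1}$.

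Let $\ell\nmid Np$ be a prime. For $G$ of weight $k$ put $\pi^*G=\ell^kG(q^\ell)$. Then
\begin{equation}\label{eq:trace}
T_\ell G=\ell^{-1}\Tr(\pi^*\langle\ell\rangle G),\qquad\pi^*A=A+pG_1,\qquad\pi^*E_2=\ell(E_2+G_2).
\end{equation}
Here $G_1$ and $G_2$ are integral classical forms on $\Gamma_0(\ell)$. The map $\Tr$ is the trace from $\Gamma_1(N)\cap\Gamma_0(\ell)$ to $\Gamma_1(N)$. It preserves integrality and is linear over $A^{\pm1}$ and $E_2$. For an integral classical form $G$ we obtain
$$
T_\ell(A^aE_2^jG)=\ell^{j-1}\sum_{\alpha,\beta\ge0}\binom a\alpha\binom j\beta p^\alpha A^{a-\alpha}E_2^{j-\beta}\Tr(G_1^\alpha G_2^\beta\,\pi^*\langle\ell\rangle G).
$$
The term $(\alpha,\beta)$ raises $es+a-j$ by $(e-1)\alpha+\beta$. Thus $L_r$ is stable under $T_\ell$, and so is $L_{r+1}+W$ for each module $W=W_{s,a,j}$ in the definition of $L_r$. The diamond operators preserve them too.

The module $(L_{r+1}+W)/L_{r+1}$ is a quotient of $M_k/(pM_k+AM_{k-p+1})$ for some $k$. Multiplication by $A$ is injective modulo $p$, and the ranks of $M_k$ and $M_{k-p+1}$ differ by a bounded amount. So these quotients have length at most some constant $D$ over $\Z_p$. In particular, $L_{r+1}+W$ is closed. It follows that $L_{r+1}$ and $L_{r+1}+W$ are $\T$-modules, and $\m^DW\subseteq L_{r+1}$. Passing to the closure of the sum gives the claim.
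\end{proof}

\begin{cor}\label{cor:decay}
For every quasimodular expansion $\sum F_m$ there are $\eps'>0$ and $C$ such that $v_p(tF_m)\ge\eps'(m+n)-C$ for all $m,n$ and $t\in\m^n$.
\end{cor}

\begin{proof}
We have $v_p(tF_m)\ge\eps m-b$. Since $\gamma(F_m)\ge-b(m+1)$, we also have $v_p(tF_m)\ge c_0n-(C_0+b)(m+1)$. Take a convex combination in which the second bound has a small positive weight.
\end{proof}

\subsection{Denominators of congruences}
A priori $\gamma(F)$ could be far smaller than $v_p(F)$, because $E_2$ is itself a $p$-adic modular form. The Sen polynomial rules this out for depleted forms.

\begin{prop}\label{prop:denominators}
\begin{enumerate}[(i)]
\item There is $C_1$ such that $\gamma(F)\ge v_p(F)-C_1(m+1)$ for all $m$ and $F\in\QM_m^\circ$.
\item For every $\eps>0$ there is $b$ such that for all $m,i$ and $F\in\QM_m^\circ$,
$$
v_p(\partial^{[i]}F)\ge v_p(F)-\eps m-b(i+1).
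$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu_m\ge0$ be minimal such that $\gamma(F)\ge v_p(F)-\nu_m$ on $\QM_m^\circ$. It is finite because this space has finite dimension. Take $c_0,C_0$ from Proposition \ref{prop:decay} at level $N^2$, and put $\mu_m=\nu_m+C_0(m+1)$.

Let $F\in\QM_m^\circ$ with $v_p(F)=0$. Let $e\ge1/c_0$ be an integer, and put $\eta=1/(ec_0)\le1$. For $t\in\m^n$ we have
$$
v_p(\phi_F(t))\ge\max(0,\,c_0n-\mu_m)\ge n/e-\eta\mu_m .
$$
Hence $v_e(\phi_F)\ge-\eta\mu_m$.

Choose an integer $b_e\ge0$ with $p^{b_e}P\in\T_e^+[z]$. Then $p^{b_ei}P(0)\cdots P(i-1)\in\T_e^+$. From \eqref{eq:sen} and $v_p(i!)\le i$ we deduce
\begin{equation}\label{eq:boot}
v_p(\partial^{[i]}F)\ge-(b_e+1)i-\eta\mu_m .
\end{equation}
First take $e$ with $\eta\le\frac12$. As $\partial^{[i]}F=0$ for $i>m$, we obtain
$$
\nu_m\le(b_e+1)m+\tfrac12\nu_m+\tfrac12C_0(m+1).
$$
This proves (i). Now $\mu_m=O(m+1)$, and (ii) follows from \eqref{eq:boot} by taking $e$ large.
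\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

Theorem \ref{thm:C} does not involve $K$, and we take $K=\Q_p$ until it has been proved.

\subsection{Counting eigenforms}
The following argument uses the periodicity of Hecke modules on the supersingular locus under multiplication by $E_{p+1}$, which goes back to Robert \cite{Ro}.

\begin{lem}\label{lem:count}
Let $0\ne t\in\T$. There is $c>0$ such that, for all large $m$, at least $cm^3$ points $x\in\Sigma_m$ have $x(t)\ne0$.
\end{lem}

\begin{proof}
Put $M=\bigoplus_kM_k$, and define $b\ge1$ by $tM\subseteq p^{b-1}M$ and $tM\not\subseteq p^bM$. Put $t'=p^{1-b}t$, an endomorphism of $M$. Choose $F\in M_{k_0}$ such that $G=t'F\notin pM$.

Let $H=A^{p^a}$, where $a\ge b$ is so large that the weight $w_H$ of $H$ exceeds $k_0$. Multiplication by $H$ commutes with $\T$ on $M/p^bM$. There are no non-zero forms of negative weight, so there is a supersingular point $z$ at which the reduction of $G$ has order $\ord_zG<p^a$.

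Put $B=E_{p+1}$. Its reduction does not vanish at any supersingular point. From $B\equiv E_2\pmod p$ and \eqref{eq:trace} we get
$$
\pi^*B\equiv\ell B+\ell AG_2\pmod p .
$$
Hence $\pi^*B^{p-1}\equiv B^{p-1}$ modulo the ideal $(p,A)$ in the ring of integral forms on $\Gamma_0(\ell)$. Put $J=B^{(p-1)p^s}$ with $s=b+p^a$, and let $w_J$ be its weight. For every $\ell\nmid Np$ we then have $\pi^*J\equiv J$ modulo $(p,A)^{s+1}\subseteq(p^b,H)$. By \eqref{eq:trace}, multiplication by $J$ commutes with $\T$ on $M/(p^b,H)$.

Thus $t(J^jF)\equiv p^{b-1}J^jG+HG_j\pmod{p^b}$ for some $G_j\in M$. Since $tM\subseteq p^{b-1}M$, the form $G_j$ is divisible by $p^{b-1}$. It follows that
$$
t'(H^iJ^jF)\equiv H^i(J^jG+Hp^{1-b}G_j)\pmod p .
$$
The right side has order exactly $ip^a+\ord_zG$ at $z$. For $k=k_0+rw_Hw_J$, there are at least $r+1$ values of $i$ for which some $H^iJ^jF$ has weight $k$. So $t'$ has rank greater than $r$ on $M_k/pM_k$.

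For $k\ge1$, the map $\theta^j$ identifies $M_k$ with the $\T$-module $\theta^jM_k\subset\V$. Under this identification $T_\ell$ is multiplied by $\ell^j$ and $[u]$ by $u^{2j}$. If $(p-1)p^{b-1}$ divides $j$, the two actions of $\T$ agree modulo $p^b$. For such $j$, the operator $t$ has rank greater than $r$ on $\theta^jM_k$.

The action on $\theta^jM_k\otimes\overline{\Q}_p$ is diagonalizable, with multiplicities bounded in terms of $N$. Different pairs $(k,j)$ give different Sen weights, and so different eigensystems. Summing over the pairs above with $k+2j\le m$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:component}
Let $R$ be the quotient of $\T$ by a minimal prime. For large $m$, the number of points of $\Sigma_m$ that factor through $R$ is $\gg m^3$. Moreover, $\dim R\le4$.
\end{prop}

\begin{proof}
For the first claim, apply Lemma \ref{lem:count} to a non-zero $t$ that annihilates the minimal prime.

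Only $O(m^2)$ points of $\Sigma_m$ come from Eisenstein series, CM forms, or forms of weight one. So some point $x$ of $R$ comes from a non-CM cuspidal newform of weight at least $2$. For such a form, Newton and Thorne \cite[Theorem B]{NT} prove that $H^1_f(\Q,\ad^0r_x)=0$.

The deduction from this is standard. The Greenberg--Wiles formula gives $H^1_f(\Q,\ad^0r_x(1))=0$. The local groups $H^2(\Q_\ell,\ad r_x)$ vanish, because the local components of a cusp form are generic. By Poitou--Tate duality, $H^2(G_{\Q,Np},\ad r_x)=0$. Since $r_x$ is odd and absolutely irreducible, the Euler characteristic formula gives $\dim H^1(G_{\Q,Np},\ad r_x)=3$. The completed local ring of $R[1/p]$ at $x$ is a quotient of the universal deformation ring of $r_x$, and so has dimension at most $3$. As $R$ is a complete local domain and $\dim R/\ker x=1$, we get $\dim R\le4$.
\end{proof}

\subsection{Some commutative algebra}
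We use Iz{u}mi's theorem in the form due to Rees \cite{Re}, cf.\ also \cite{HS}. Let $(R,\m)$ be a complete Noetherian local domain, and let $w$ be a divisorial valuation centred at $\m$. Then there is $C$ such that $t\in R$ and $w(t)\ge Cr$ imply $t\in\m^r$.

\begin{lem}\label{lem:izumi}
Let $(R,\m)$ be a complete Noetherian local domain of characteristic $0$ and dimension $d\le4$, with finite residue field of characteristic $p$. There is $C$ such that for all $n,r\ge1$ and $t\in R\setminus\m^r$,
$$
\log_p\#\,R/(tR+\m^n)\le Crn^3 .
$$
\end{lem}

\begin{proof}
By Cohen's theorem, $R$ is finite over a subring $\Lambda=\Z_p[[x_1,\dots,x_{d-1}]]$, say with $g$ generators as a module. Let $\mathfrak n$ be the maximal ideal of $\Lambda$, and let $\ord$ be the $\mathfrak n$-adic valuation. Let $y\in\Lambda\cap tR$ be the norm of $t$.

The number $\ord y$ is a fixed linear combination, with positive coefficients, of the values at $t$ of the finitely many extensions of $\ord$ to the fraction field of $R$. These extensions are divisorial and centred at $\m$. By Izumi's theorem, $\ord y=O(r)$.

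Finally, $R/(tR+\m^n)$ is a quotient of $(\Lambda/(y,\mathfrak n^n))^g$. The graded ring of $\Lambda$ is a polynomial ring in $d$ variables, so $\Lambda/(y,\mathfrak n^n)$ has length at most $n^{d-1}\ord y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{proof}
By Propositions \ref{prop:decay} and \ref{prop:denominators} (i),
$$
v_p(tF)\ge v_p(F)+c_0n-(C_0+C_1)(m+1)\qquad(F\in\QM_m^\circ,\ t\in\m^n).
$$
Take $n=Cm$ with $C$ large. By Lemma \ref{lem:duality}, every $\Z_p$-valued functional on the free module $\T/I_m$ then sends $\m^{Cm}$ into $p^m\Z_p$. This is the first inclusion.

Let $R$ be the quotient of $\T$ by a minimal prime. By Proposition \ref{prop:component}, the finite $\Z_p$-module $R/I_mR$ has rank $\gg m^3$ for large $m$. For $t\in I_m$, the first inclusion therefore gives
$$
\log_p\#\,R/(tR+\m^{Cm}R)\ge\log_p\#\,R/(I_mR+p^mR)\gg m^4 .
$$
Lemma \ref{lem:izumi} now shows that $tR\subseteq\m^{\lfloor c'm\rfloor}R$, with $c'>0$ independent of $t$ and $m$.

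Since $\T$ is reduced, it embeds into the finite product of the rings $R$. By the Artin--Rees lemma, $I_m\subseteq\m^{\lfloor c'm\rfloor-C'}$ for a constant $C'$ and all large $m$. Decreasing $c'$ gives the second inclusion for all $m\ge1$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Conditions (ii) and (iii) both say that $v_e(\phi_f)>-\infty$ for some $e$. If (i) holds, then $f$ has a quasimodular expansion of level $N^2$ by Proposition \ref{prop:expansion}, and Corollary \ref{cor:decay} gives (ii).

Assume (ii). By Theorem \ref{thm:C} there are $\eps_1>0$ and $C$ such that $\phi_f$ has valuation at least $2\eps_1m-C$ on $I_m$. Choose $f_m\in\QM_m^\circ$ as in \eqref{eq:approx}, with $f_0=0$, and put $F_m=f_m-f_{m-1}$. After enlarging $C$ we have
\begin{equation}\label{eq:final}
f=\sum_{m\ge1}F_m,\qquad F_m\in\QM_m^\circ,\qquad v_p(F_m)\ge2\eps_1m-C .
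\end{equation}
Proposition \ref{prop:denominators} (ii), with $\eps=\eps_1$, shows that this is a quasimodular expansion. So (i) holds by Proposition \ref{prop:expansion}.

Finally, $f$ has weight $\kappa$ exactly when $\phi_f$ vanishes on the ideal generated by $[u]-\kappa(u)$, for a topological generator $u$ of $\Z_p^\times$. As $\X$ is quasi-Stein, the quotient of $\OO(\X_K)$ by this ideal is $\OO(\X_\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, we have to show that a nearly overconvergent $f\in\V^\circ$ of weight $\kappa$ is overconvergent if and only if $\delta f=0$.

Suppose that $\delta f=0$, and take the expansion \eqref{eq:final}. By Corollary \ref{cor:decay}, the series $\sum\phi_{F_m}$ converges to $\phi_f$ in the dual of $\T_e$ for large $e$. So \eqref{eq:sen} may be applied term by term. For $i\ge1$ this gives
$$
12^i\,\theta^i\sum_m\partial^iF_m=P(1)\cdots P(i-1)\,\delta f=0 .
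$$
As $\theta$ is injective on depleted series, $\sum_m\partial^{[i]}F_m=0$. By Proposition \ref{prop:expansion} (ii), $f$ is overconvergent.

Conversely, let $f$ be overconvergent, with a holomorphic expansion $\sum F_m$ of level $N^2$. By Corollary \ref{cor:decay}, the functionals $t\mapsto a_1(tF_m)$ sum to $\phi_f$ in the dual of $\T(N^2)_e$ for large $e$. Each of them is a linear combination of eigensystems of classical modular forms, and $\delta$ vanishes at all of these. Hence $\delta f=0$.
\end{proof}

\section{Some applications}\label{sec:appl}

We first specialize the theorems to a point. The second sentence below is Gouv\^ea's conjecture together with its converse. In comparison with \cite{Pa1}, there is no hypothesis on $r_x$.

\begin{cor}
For every $x\in\X(K)$, the eigenform $f_x=\sum_{(n,Np)=1}x(T_n)q^n$ is nearly overconvergent. It is overconvergent if and only if $0$ is a Hodge--Tate--Sen weight of $r_x$.
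\end{cor}

Next we return to Coleman's conjecture. It can be phrased as a linear lower bound for the coefficients in a Katz expansion over weight space, cf.\ \cite{AKW}. Here is the corresponding statement for the universal eigenform. Take $K=\Q_p$. Choose $F_1,F_2,\dots$ and $m_1\le m_2\le\cdots$ such that, for each $m$, the $F_i$ with $m_i\le m$ form a basis of $\QM_m^\circ\cap\Z_p[[q]]$.

\begin{cor}
With $c$ as in Theorem \ref{thm:C}, there is an expansion
$$
\sum_{(n,Np)=1}T_nq^n=\sum_{i\ge1}t_iF_i,\qquad t_i\in\m^{\lfloor c(m_i-1)\rfloor}.
$$
\end{cor}

\begin{proof}
By Lemma \ref{lem:duality}, the $F_i$ with $m_i\le m$ give a basis of the dual of $\T/I_m$. Let $(t_i)$ be the dual topological basis of $\T=\varprojlim\T/I_m$. Then the identity holds, and $t_i\in I_{m_i-1}$. Now apply Theorem \ref{thm:C}.
\end{proof}

At a point $x$, the terms of weight $m$ therefore have valuation at least $\lfloor c(m-1)\rfloor\lambda(x)$, where $\lambda(x)=\min_{t\in\m}v_p(x(t))$. Thus $\lambda(x)$ takes over the role that $\min(1,v_p(w))$ has for the Eisenstein family.

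Finally, Gouv\^ea and Mazur \cite{GM} asked whether overconvergent forms can be recovered from eigenforms of finite slope. Our results give a completeness theorem at infinite slope. Call a form \emph{Hecke finite} if its translates under $\T$ span a finite-dimensional space. Over $\overline{\Q}_p$, such a form is a finite sum of generalized eigenforms.

\begin{cor}
Let $f\in\V^\circ$ be overconvergent of weight $k\in\Z$. For some $\rho>0$, the form $f$ is a limit in the norm $\|\cdot\|_\rho$ of Hecke finite overconvergent forms of weight $k$ in $\V^\circ$.
\end{cor}

\begin{proof}
Let $S_e$ be the affinoid algebra of $\X_k^0\cap\X_e$, and let $S_e'$ be its dual. By Theorem \ref{thm:B}, $\phi_f\in S_e'$ for some $e$. Let $W\subseteq S_e'$ consist of the functionals that vanish on an ideal of finite codimension. They correspond to Hecke finite forms. By Krull's intersection theorem, they separate the elements of $S_e$.

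We claim that $\phi_f$ lies in the norm closure of the image of $W$ in $S_{e+1}'$. Let $\xi\in S_{e+1}''$ vanish on that image. The restriction map $S_{e+1}\to S_e$ is compact, so its bidual takes $\xi$ into $S_e$. The resulting element is killed by $W$ and is therefore zero. Hence $\xi(\phi_f)=0$, and the claim follows from the Hahn--Banach theorem.

For functionals in the unit ball of $S_{e+1}'$, the constants in \eqref{eq:final} can be chosen uniformly. The proof of Proposition \ref{prop:expansion} then gives one radius $\rho$ and one bound for $\|\cdot\|_\rho$. So $\phi\mapsto f_\phi$ is a bounded map from $S_{e+1}'$ to $H^0(X(\rho),\omega^k)$, and the corollary follows.
\end{proof}

\end{document}
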